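\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Singular sets of $\Z/2$-harmonic spinors]{A topological characterization of the smooth singular sets of $\Z/2$-harmonic spinors}
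\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The links and surfaces that are singular sets of $\Z/2$-harmonic spinors, for some metric on a closed oriented manifold $M$ of dimension $3$ or $4$, are determined. A submanifold $Z$ of codimension two occurs if and only if it is dual to $w_2(M)$. In dimension $3$ the spinor can always be chosen nondegenerate. In dimension $4$ this is possible if and only if $2\chi(M)+3\sigma(M)+2\chi(Z)+3Z\cdot Z=0$. In particular, every knot and link in $S^3$ is the singular set of a nondegenerate $\Z/2$-harmonic spinor. The proofs rest on a relative $h$-principle for nowhere vanishing harmonic spinors.
\end{abstract}

\maketitle

\section{Introduction}
A $\Z/2$-harmonic spinor is a solution of the Dirac equation that is defined up to sign, and that branches and vanishes along a set of codimension two. Such spinors were introduced by Taubes. They describe how solutions of several gauge theoretic equations degenerate, see \cite{Tau,HW}. We ask which smooth submanifolds of a closed manifold of dimension $3$ or $4$ can be the branching set when the metric is free to vary.

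In dimension $3$, Doan and Walpuski \cite{DW} proved an existence theorem for twisted Dirac operators on manifolds with $b_1>1$, with no control of the singular set. He and Parker \cite{HP} constructed examples that branch along fibers of Seifert fibrations. By gluing, and allowing a perturbation of the spin connection, they realized infinitely many links in every closed oriented $3$-manifold, among them the $(2k,0)$-cables of any knot. They list general criteria for existence as an unresolved question. In dimension $4$ there are the square roots of holomorphic $2$-forms on K\"ahler surfaces, and the homogeneous examples of Taubes and Wu \cite{TW}.

More is known about $\Z/2$-harmonic $1$-forms. Haydys \cite{Hay} showed that their singular set in an integral homology $3$-sphere is never a knot. Realization theorems were proved by Chen, He, and Salm \cite{CHS} in $\R^n$, and by Chen and He \cite{CH} for pairs of knots lying in disjoint balls in a closed $3$-manifold. Haydys, Mazzeo, and Takahashi conclude \cite{HMT} by observing that examples are much harder to construct for spinors, and they pose this as a challenge.

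Here we solve the realization problem for smooth singular sets of spinors, using the unperturbed spin Dirac operator. The statements require some terminology. Throughout, $M$ is a closed connected oriented manifold of dimension $n\in\{3,4\}$, and $Z\subset M$ is a nonempty closed submanifold of codimension $2$. We do not assume that $Z$ is connected or orientable. A spin structure $\mathfrak s$ on $M\setminus Z$ is \emph{branched along $Z$} if it extends over no normal disk of $Z$. If $M$ is spin, such an $\mathfrak s$ is a spin structure of $M$ twisted by a real line bundle with monodromy $-1$ around every meridian. A branched spin structure exists if and only if $Z$ is \emph{characteristic}, that is, dual modulo $2$ to $w_2(M)$, see Lemma \ref{char}. For $n=3$ this means that $[Z]=0$ in $H_1(M;\Z_2)$.

Let $g$ be a smooth metric on $M$, and let $\mathfrak s$ be branched along $Z$. A \emph{$\Z/2$-harmonic spinor with singular set $Z$} is a spinor $\psi$ for $(g,\mathfrak s)$ on $M\setminus Z$, of positive chirality if $n=4$, such that $D\psi=0$, $\nabla\psi\in L^2$, and $|\psi|$ extends to a H\"older continuous function on $M$ whose zero set is exactly $Z$. We call $\psi$ \emph{nondegenerate} if for some $C>0$
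\begin{equation}\label{nondeg}
C^{-1}\dist(\cdot,Z)^{1/2}\le|\psi|\le C\dist(\cdot,Z)^{1/2}.
\end{equation}

\begin{theorem}\label{one}
There is a metric on $M$ that admits a $\Z/2$-harmonic spinor with singular set $Z$ if and only if $Z$ is characteristic. The branched spin structure can be prescribed. If $n=3$, the spinor can be chosen nondegenerate.
\end{theorem}

Thus every link in $S^3$ and every closed surface in $S^4$ is a singular set. In particular, Haydys' restriction has no analogue for spinors.

In dimension $4$ nondegeneracy is obstructed. Let $\chi$ and $\sigma$ denote Euler characteristic and signature, let $Z\cdot Z$ be the normal Euler number of $Z$, and put
\[
\delta(Z)=-\tfrac14\big(2\chi(M)+3\sigma(M)+2\chi(Z)+3Z\cdot Z\big).
\]

\begin{theorem}\label{two}
Let $n=4$ and let $\mathfrak s$ be branched along $Z$. Then $\delta(Z)$ is an integer. There is a metric on $M$ for which $\mathfrak s$ admits a nondegenerate $\Z/2$-harmonic spinor with singular set $Z$ if and only if $\delta(Z)=0$. In general, the spinor in Theorem \ref{one} can be chosen so that there are $|\delta(Z)|$ points of $Z$ outside any neighborhood of which an estimate \eqref{nondeg} holds.
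\end{theorem}

For example, a connected orientable surface in $S^4$, however knotted, is the singular set of a nondegenerate $\Z/2$-harmonic spinor exactly when it has genus $2$. A projective plane in $S^4$ is such a set exactly when its normal Euler number is $-2$.

The scheme of the proofs is taken from Andersson \cite{And}, who realized every framed link in $S^3$ as the singularity link of a locally stable map into $\R^4$. He places a normal form along the link, adjusts it until the obstruction to a formal extension vanishes, and applies the relative $h$-principle for immersions on the complement. We do the same for pairs consisting of a metric and a spinor. The Dirac equation is not an open condition, and the main work is to prove the relative $h$-principle that is needed, Theorem \ref{ext}.

Section \ref{background} fixes conventions and computes the Dirac operator in a frame. In Section \ref{invariant} we identify $\delta(Z)$ with an Euler number. Section \ref{realization} constructs the spinor near $Z$, and Section \ref{extension} contains the $h$-principle. Theorems \ref{one} and \ref{two} are deduced in Section \ref{proofs}.

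\section{Spinors and singularities}\label{background}
The material in this section is mostly standard. Subsection \ref{frames} turns the Dirac equation into an equation for a coframe, and Subsection \ref{polar} separates variables near $Z$.

\subsection{Spin structures}
We regard a spin structure as a double cover of the bundle of all positive frames, so that it does not depend on a metric. Let $\Sp\cong\HH$ be the spinor module if $n=3$, and the positive half-spinor module if $n=4$. The Clifford generators $\gamma_a$ satisfy $\gamma_a^2=-1$ and commute with the right action of $\HH$. If $n=4$, then $\gamma_1\gamma_2\gamma_3\gamma_4=-1$ on $\Sp$. A \emph{spinor} is a section of the associated bundle $S$, which has real rank $4$.

\begin{lemma}\label{char}
A spin structure branched along $Z$ exists if and only if $Z$ is characteristic.
\end{lemma}

\begin{proof}
The obstruction to extending a spin structure from $M\setminus Z$ to $M$ is a class in $H^2(M,M\setminus Z;\Z_2)$ that maps to $w_2(M)$. The structure is branched exactly when this class is the Thom class of $Z$, which maps to the dual of $[Z]$. This proves necessity. If $Z$ is characteristic, then $M\setminus Z$ has a spin structure. Its obstruction differs from the Thom class by the coboundary of an element of $H^1(M\setminus Z;\Z_2)$, and we twist by that element.
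\end{proof}

\subsection{Unit spinors and frames}\label{frames}
Let $e=(e^1,\dots,e^n)$ be a positive orthonormal coframe, with dual frame $(e_a)$ and a chosen lift to the spin structure. Put
\[
\omega_a=*e^a=\iota_{e_a}\vol,\qquad \tau=\sum_a e^a\wedge de^a .
\]
Then $d\omega_a=\dv(e_a)\vol$. Spinors become $\Sp$-valued functions, and
\begin{equation}\label{dirac}
D\psi=\sum_a\gamma_a\big(e_a(\psi)+\tfrac12\dv(e_a)\psi\big)-\tfrac14\tau\cdot\psi .
\end{equation}
Indeed, with $\Gamma_{abc}=g(\nabla_{e_a}e_b,e_c)$, the zeroth order part of $D$ is $\frac14\sum\Gamma_{abc}\gamma_a\gamma_b\gamma_c$. The terms with a repeated index give the divergences. The others give $-\frac14\tau$, because $\tau=-\sum\Gamma_{abc}e^a\wedge e^b\wedge e^c$.

Fix a unit vector $s_0\in\Sp$. A lifted coframe is \emph{adapted} to a spinor $\psi$ of unit length if $\psi$ is represented by the constant $s_0$. The group $\operatorname{Spin}(n)$ acts transitively on the unit sphere of $\Sp$, and freely if $n=3$. Hence adapted coframes exist over contractible sets, and for $n=3$ there is a unique global one. Conversely, a lifted coframe determines a metric and a unit spinor to which it is adapted. Define
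\[
F(e)=\begin{cases}(d\omega_1,d\omega_2,d\omega_3,\tau)&\text{if }n=3,\\[2pt]
\tau-2\sum_a\dv(e_a)\,\omega_a&\text{if }n=4.\end{cases}
\]
When $n=3$ we identify a $3$-form $G$ with $(0,0,0,G)$.

\begin{definition}
A unit spinor is \emph{balanced} if $F(e)$ is a $3$-form for its adapted coframes $e$. For $n=3$ this says that the $\omega_a$ are closed. For $n=4$ it always holds.
\end{definition}

\begin{lemma}\label{defect}
A harmonic unit spinor is balanced. If $\psi$ is balanced, then $F(e)$ does not depend on the adapted coframe, and $D\psi=-\frac14F(e)\cdot\psi$.
\end{lemma}

\begin{proof}
Apply \eqref{dirac} to $s_0$. If $n=3$, then $3$-forms act as real scalars, and $s_0,\gamma_1s_0,\gamma_2s_0,\gamma_3s_0$ are linearly independent. If $n=4$, then $\omega_a\cdot s_0=\gamma_as_0$, so $G\mapsto G\cdot s_0$ is injective on $3$-forms.
\end{proof}

The relation between spinors and divergence free frames in dimension $3$ is well known, see for instance \cite{Lin}. Recall also that $\psi$ is harmonic for $g$ if and only if $u^{-(n-1)/2}\psi$ is harmonic for $u^2g$. If $\psi$ vanishes nowhere, the choice $u=|\psi|^{2/(n-1)}$ gives a unit spinor, which we call the \emph{normalization} of $\psi$. For $n=3$ we write $\omega_a(\psi)$ for the forms $\omega_a$ of the normalization. They satisfy $|\omega_a(\psi)|_g=|\psi|^2$, and they are closed where $\psi$ is harmonic.

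\subsection{The Dirac operator near $Z$}\label{polar}
Let $\mathfrak s$ be branched along $Z$. Identify a tubular neighborhood of $Z$ with the normal bundle $N$. A metric on $Z$, a fiber metric on $N$, and a metric connection determine a smooth metric $g_N$ on $N$. Write $N\setminus Z=(0,\infty)\times P$, where $P$ is the unit circle bundle. Over a disk in $Z$ there is a positive orthonormal \emph{polar coframe}
\[
e^1=dr,\qquad e^2=r(d\theta+\alpha),\qquad e^i\ \ (3\le i\le n),
\]
where the connection form $\alpha$ and the $e^i$ are pulled back from $Z$. If $n=4$, write $d\alpha=b\,e^3\wedge e^4$. The function $b$ is globally defined on $Z$, since $\alpha$ and $e^3\wedge e^4$ change sign together. If $n=3$, put $b=0$.

Along a meridian the polar coframe turns once relative to a coframe that extends over the normal disk. Since $\mathfrak s$ is branched, the polar coframe lifts to $\mathfrak s$. So spinors are locally $\Sp$-valued functions that are $2\pi$-periodic in $\theta$. The transition functions are independent of $r$ and $\theta$, and $S$ is the pullback of a bundle $S_P$ over $P$. Define
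\[
J=\gamma_1\gamma_2,\qquad K=J\partial_\theta,\qquad A=\sum_{i\ge3}\gamma_1\gamma_i\big(e_i+\tfrac12\dv(e_i)\big).
\]
We have $\dv e_1=1/r$, $\dv e_2=0$, and $\tau=re^2\wedge d\alpha$. By \eqref{dirac}, the equation $D\psi=0$ for $g_N$ reads
\begin{equation}\label{radial}
\Big(\partial_r+\frac1{2r}-\frac{br}4\Big)\psi=\Big(\frac Kr+A\Big)\psi ,
\end{equation}
compare \cite{AB}. The operators $K$ and $A$ are independent of $r$ and globally defined on sections of $S_P$. They are formally self-adjoint, and they anticommute.

For $k\in\Z$ let $E_k\to Z$ be the bundle whose fiber at $p$ consists of the solutions of $K\varphi=k\varphi$ on the circle $P_p$. These are the functions $\exp(-k\theta J)s$ with $s\in\Sp$. Hence $E_k$ has rank $4$, and its elements have constant length along the circle. The operator $A$ maps $\Gamma(E_k)$ to $\Gamma(E_{-k})$. Its square is a formally self-adjoint operator of Laplace type on $\Gamma(E_k)$.

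\section{The invariant $\delta$}\label{invariant}
In this section $n=4$. We show that $\delta(Z)$ is the obstruction to extending the leading term of a nondegenerate spinor without zeros.

Orient $S$ as a complex bundle. A nowhere vanishing section $\xi$ of $S_P$ can be viewed as a section of $S$ over the boundary of a tube around $Z$. Let $\eu(\xi)$ be the algebraic number of zeros of a generic extension of $\xi$ to the complement $W$ of the tube. Since $W$ is connected, $\xi$ extends without zeros if and only if $\eu(\xi)=0$.

\begin{proposition}\label{euler}
If $\varphi\in\Gamma(E_1)$ vanishes nowhere, then $\eu(\varphi)=\delta(Z)$.
\end{proposition}

\begin{proof}
Clifford multiplication identifies the bundle $\Lambda^+$ of self-dual $2$-forms with $\mathfrak{su}(S)$. A nonzero spinor $\xi$ determines a frame $t_\xi\colon\operatorname{Im}\HH\to\Lambda^+$ by $t_\xi(q)\cdot\xi=\xi q$. The trivialization $t_\varphi$ over $P$ splits the number $p_1(\Lambda^+)[M]=2\chi(M)+3\sigma(M)$ into two relative Pontryagin numbers. The one over $W$ is $-4\eu(\varphi)$, because $p_1(\mathfrak{su}(S))=-4c_2(S)$. It remains to show that the one over the tube is $-2\chi(Z)-3Z\cdot Z$.

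Both sides of this assertion double when we pass to the orientation cover of $Z$. We may therefore assume that $N$ and $TZ$ are complex line bundles whose sum has the orientation of $M$. Then $\Lambda^+=\R\oplus(TZ\otimes N)$ over the tube, and rotation of $N$ by the angle $\theta$ acts as $1\oplus e^{i\theta}$.

In the polar frame $\varphi(\theta)=\exp(-\theta J)\varphi(0)$, and $\exp(-\theta J)$ covers rotation of $N$ by $-2\theta$. The polar frame itself has turned by $\theta$. Hence
\[
t_\varphi(e^{i\theta}v)=(1\oplus e^{-i\theta})\,t_\varphi(v)\qquad\text{for }v\in P.
\]
Put $L=TZ\otimes N^{2}$. The formula shows that $t_\varphi(v)$, followed by tensoring the second summand with $v$, depends only on the base point of $v$. It therefore trivializes $\R\oplus L$ over $Z$.

Let $\pi\colon\hat N\to Z$ be the double of the tube, oriented by its first half. Glue $TZ\otimes N$ over the first half to $L$ over the second half by tensoring with $v$. This gives a line bundle $\hat L$, and the number we seek is $p_1(\R\oplus\hat L)[\hat N]=c_1(\hat L)^2[\hat N]$. Now $c_1(\hat L)=\pi^*c_1(L)-U$, where $U$ is dual to the zero section of the first half. Consequently
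\[
c_1(\hat L)^2[\hat N]=-2\big(\chi(Z)+2Z\cdot Z\big)+Z\cdot Z=-2\chi(Z)-3Z\cdot Z.\qedhere
\]
\end{proof}

\begin{proposition}\label{necessary}
If $Z$ is the singular set of a nondegenerate $\Z/2$-harmonic spinor $\psi$ for a metric $g$, then $\delta(Z)=0$.
\end{proposition}

\begin{proof}
Use the normal exponential map and the data induced by $g$ in Subsection \ref{polar}. Then $g=g_N$ along $Z$. Identify the orthonormal frames, and so the spinors, of the two metrics by the positive symmetric isometry between them. Put $\xi_r=r^{-1/2}\psi(r,\cdot)\in\Gamma(S_P)$, and let $\Pi$ be the $L^2$-projection onto $E_1$ on each circle. We claim that $\xi_r-\Pi\xi_r\to0$ uniformly as $r\to0$. (Much finer expansions are known in dimension $3$, see \cite{Tak,Par}.)

Suppose that the difference stays bounded away from zero on circles $P_{p_j}$, at radii $r_j\to0$. Dilate by $r_j^{-1}$ about $p_j$. By \eqref{nondeg} and interior elliptic estimates, a subsequence of $r_j^{-1/2}\psi$ converges locally smoothly to a harmonic spinor $\psi_\infty$ on the flat space $(\R^2\setminus0)\times\R^2$, with $|\psi_\infty|\le Cr^{1/2}$. In a parallel frame the components of $\psi_\infty$ are harmonic functions, antiperiodic in $\theta$.

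Let $u_m(r,y)e^{im\theta}$, with $m\in\frac12+\Z$, be a Fourier mode of a component, and put $d=2+2|m|$. Then $r^{-|m|}u_m$ is harmonic on $(\R^d\setminus0)\times\R^2$, when $r$ is read as the radius in $\R^d$. It is $O(r^{1/2-|m|})$ uniformly in $y$, and $\frac12-|m|>2-d$, so its singularity is removable. The extension is bounded by the mean value property. Hence it is constant, and it is zero if $|m|>\frac12$. Thus $\psi_\infty=r^{1/2}\xi(\theta)$, and \eqref{radial} gives $K\xi=\xi$. This contradiction proves the claim.

Since $|\xi_r|\ge C^{-1}$, for small $r$ the segment from $\xi_r$ to $\Pi\xi_r$ consists of nowhere vanishing sections. As $\psi$ has no zeros outside $Z$, Proposition \ref{euler} gives $\delta(Z)=\eu(\Pi\xi_r)=\eu(\xi_r)=0$.
\end{proof}

\section{Local realization}\label{realization}
We now construct a harmonic spinor near $Z$ whose extension to the rest of $M$ is topologically unobstructed.

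If $n=4$, a change of the connection on $N$ adds to $d\alpha$ an arbitrary exact $2$-form with values in the orientation bundle of $Z$. We may therefore assume that $b$ is locally constant. Call a section of $E_k$ \emph{finite} if it is a finite sum of eigensections of $A^2$. Finite sections are dense in $\Gamma(E_k)$ in the $C^\infty$ topology.

\begin{lemma}\label{series}
Let $k\ge1$, and let $\varphi\in\Gamma(E_k)$ be finite. Define $c_0=1$ and $c_m=c_{m-1}/(m+k-(-1)^mk)$. Then
\[
\Psi(\varphi)=r^{k-1/2}e^{br^2/8}\sum_{m\ge0}c_mr^mA^m\varphi
\]
is a harmonic spinor for $g_N$ on $N\setminus Z$.
\end{lemma}

\begin{proof}
We have $0<c_m\le1/m!$, and $\varphi$ lies in a finite dimensional $A$-invariant space of smooth sections. So the series converges with all its derivatives. Since $KA^m\varphi=(-1)^mkA^m\varphi$, Equation \eqref{radial} reduces to the recursion for $c_m$.
\end{proof}

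\begin{proposition}\label{local}
For some $r_0>0$ there is a nowhere vanishing harmonic spinor $\psi$ for $g_N$ on $\{0<r\le r_0\}$ with the following properties.
\begin{enumerate}
\item[(a)] $|\psi|=O(r^{1/2})$ and $|\nabla\psi|=O(r^{-1/2})$.
\item[(b)] If $n=3$, then $r^{-1/2}|\psi|$ has a positive lower bound.
\item[(c)] If $n=4$, then $\eu(\psi(r_0,\cdot))=0$, and there are $|\delta(Z)|$ points of $Z$ outside any neighborhood of which $r^{-1/2}|\psi|$ has a positive lower bound.
\end{enumerate}
\end{proposition}

\begin{proof}
The rank of $E_1$ exceeds $\dim Z$, so $E_1$ has a nowhere vanishing finite section $\varphi$. If $n=3$, or if $n=4$ and $\delta(Z)=0$, take $\psi=\Psi(\varphi)$. In the second case (c) follows from Proposition \ref{euler}.

Now let $n=4$ and $m=|\delta(Z)|>0$. Choose points $p_1,\dots,p_m\in Z$. Near each of them fix a polar coframe and positive coordinates $(z,y)$, where $z=re^{i\theta}$ and $y\in\R^2$ is centered at $p_j$. Identify the real vector space $\Sp$ with $\C^2$ so that $J$ is multiplication by $i$, and regard $y$ as a point of $\R^2\subset\C^2$.

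Since $S^3$ is simply connected, there is a section of $E_1$ that equals $e^{-i\theta}y$ near each $p_j$ and has no other zeros. Approximate it in $C^1$ by a finite section $\varphi_1$ with the same $1$-jets at the $p_j$. This is possible because only finitely many linear conditions are imposed on a dense subspace. Then $\varphi_1$ vanishes only at the $p_j$. Let $d$ be one of the two vectors $(1,\pm i)$, and let $\varphi_2\in\Gamma(E_2)$ be finite and equal to $e^{-2i\theta}d$ at every $p_j$. For $t>0$ put
\[
\psi=\Psi(\varphi_1)+t\Psi(\varphi_2),\qquad \Xi=r^{-1/2}e^{-br^2/8}\psi .
\]
Then (a) holds, and $\Xi$ extends smoothly to $r=0$, where it equals $\varphi_1$. Near $p_j$,
\[
e^{i\theta}\Xi=\Lambda+rc(\theta)+O(|y|^2+r^2),\qquad \Lambda(z,y)=y+t\bar zd,
\]
where $c(\theta)=\frac13e^{i\theta}(A\varphi_1)(p_j,\theta)$ is independent of $t$. The imaginary part of $\Lambda$ is $t(-\operatorname{Im}z,\pm\operatorname{Re}z)$. Hence $\Lambda$ is a real linear isomorphism, and the two choices of $d$ give determinants of opposite signs. Moreover $|\Lambda|\ge c'(|y|+tr)$ with $c'>0$ independent of $t$.

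Fix $t$ large, then $\rho$ small, and then $r_0\le\rho$ small. We obtain $|e^{i\theta}\Xi-\Lambda|\le\frac12|\Lambda|$ on each box $Q_j=\{|y|\le\rho,\ r\le r_0\}$ in $[0,r_0]\times P$, and $\Xi\ne0$ outside these boxes. So $\Xi$ vanishes only on the circles $\{0\}\times P_{p_j}$. This gives the lower bound in (c).

It remains to compute the Euler number. Let $\zeta(r,y)$ be a cutoff function that equals $1$ near $(0,0)$ and vanishes near $|y|=\rho$ and near $r=r_0$. On each $Q_j$ add $\epsilon\zeta e^{-i\theta}(i,0)$ to $\Xi$, with $\epsilon>0$ small, and call the result $\Xi'$. Consider on $Q_j$ the homotopy
\[
\Lambda+s(e^{i\theta}\Xi-\Lambda)+\epsilon\zeta\,(i,0),\qquad 0\le s\le1,
\]
which ends at $e^{i\theta}\Xi'$. It has no zeros where $|y|=\rho$ or $r=r_0$. Where $r=0$, its real part vanishes only at $y=0$, and there its imaginary part is nonzero. For $s=0$ it has exactly one zero, whose sign is that of $\det\Lambda$.

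Thus $\Xi'(0,\cdot)$ is a nowhere vanishing section of $E_1$, and the algebraic number of zeros of $\Xi'$ in $[0,r_0]\times P$ is $m$ for one choice of $d$ and $-m$ for the other. Choose $d$ so that this number is $\delta(Z)$. By Proposition \ref{euler},
\[
\eu(\psi(r_0,\cdot))=\eu(\Xi'(0,\cdot))-\delta(Z)=0.\qedhere
\]
\end{proof}

\section{Extension}\label{extension}
The aim of this section is the following relative $h$-principle. It takes the place that the Smale--Hirsch theorem has in \cite{And}.

\begin{theorem}\label{ext}
Let $W$ be a compact connected spin manifold of dimension $n\in\{3,4\}$ with nonempty boundary. Let $g$ be a metric on $W$, and let $\psi$ be a nowhere vanishing spinor that is harmonic near $\partial W$. If $n=3$, assume that
\begin{equation}\label{flux}
\int_{\partial W}\omega_a(\psi)=0\qquad\text{for }a=1,2,3.
\end{equation}
Then there are a smooth metric $g'$ and a nowhere vanishing harmonic spinor $\psi'$ for $g'$ such that $(g',\psi')=(g,\psi)$ near $\partial W$.
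\end{theorem}

Condition \eqref{flux} is necessary by Stokes' theorem. In Subsection \ref{balancing} we make the spinor balanced. The remaining subsections remove the $3$-form $F(e)$, one ball at a time.

\subsection{Balanced spinors}\label{balancing}
The next lemma is the relative form of Gromov's theorem on divergence free framings, see \cite[p.~182]{Gro} and \cite[Corollary 20.4.3]{EM}. We use the convex integration theorem \cite[Theorem 18.4.1]{EM}. It states that a formal solution of an open ample first order relation, holonomic near a closed set, is homotopic through formal solutions to a holonomic one, relative to a neighborhood of that set.

\begin{lemma}\label{gromov}
Let $n=3$, and let $(g,\psi)$ be as in Theorem \ref{ext} with $|\psi|=1$. Then there are a metric and a balanced unit spinor on $W$ that agree with $(g,\psi)$ near $\partial W$.
\end{lemma}

\begin{proof}
Identify $2$-forms with vector fields by a volume form. Then $e\mapsto(\omega_a)$ is a fiberwise diffeomorphism from positive coframes to positive bases of $2$-forms. By \eqref{flux}, $d\omega_a=d\zeta_a$ for $2$-forms $\zeta_a$ that vanish near $\partial W$. Consider the open relation, on triples of $1$-forms $\alpha_a$, that the forms $\omega_a-\zeta_a+d\alpha_a$ be a positive basis.

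Along a principal subspace with conormal $\xi$, the three corresponding vectors vary freely parallel to $\ker\xi$. So one row of a $3\times3$ matrix is fixed and two rows are free. The set where the determinant is positive is either empty or affinely equivalent to $GL^+(2)\times\R^2$. The latter set is connected, and its convex hull is the whole space. Hence the relation is ample.

It has a formal solution that vanishes near $\partial W$, in which the formal exterior derivative of $\alpha_a$ is $\zeta_a$. Convex integration gives a positive basis of closed $2$-forms, homotopic to $(\omega_a)$ through positive bases relative to a neighborhood of $\partial W$. Lift the corresponding homotopy of coframes to the spin structure.
\end{proof}

\subsection{The linearized equation}
Let $B$ be the open unit ball in $\R^n$, and let $e$ be a smooth positive coframe on $\R^n$. Let $L$ be the linearization of $F$ at $e$. From here on $\alpha=\frac14$ is a H\"older exponent. If $n=4$, let $\cF$ be the closure in $C^\alpha$ of the smooth $3$-forms with compact support in $B$. If $n=3$, let $\cF$ be the closure of the quadruples $(w_1,w_2,w_3,w_0)$ of such forms with $\int w_a=0$ for $a=1,2,3$.

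An \emph{operator of order $m$} will mean a pseudodifferential operator on $\R^n$ of class $S^m_{1,0}$ with compactly supported kernel. It maps $C^{k+m,\alpha}$ boundedly to $C^{k,\alpha}$ when $k$ and $k+m$ are nonnegative integers, see \cite{Tay}. We use the Bogovski\u{\i} operator $T$ of $B$, which takes $n$-forms to $(n-1)$-forms, cut off outside a neighborhood of $\bar B$. By Costabel and McIntosh \cite{CM}, $T$ has order $-1$ and preserves $C_c^\infty(B)$. For $w\in C_c^\infty(B)$ it satisfies $dTw=w-(\int w)\vartheta$, where $\vartheta\in C_c^\infty(B)$ is a fixed $n$-form.

\begin{lemma}\label{parametrix}
There are operators $R$ and $\cK$ of order $-1$ that preserve $C_c^\infty(B)$, such that for all $w\in\cF$ we have $LRw=w+\cK w$ and $\cK w$ is a $3$-form.
\end{lemma}

\begin{proof}
A variation $\dot e^a=\sum m_{ab}e^b$ produces $\dot\omega_a=\sum k_{ab}\omega_b$, where $k=(\operatorname{tr}m)I-m^T$. The map $m\mapsto k$ is invertible and preserves the skew part. We may therefore describe variations by $\dot\omega=(\dot\omega_a)$. Put
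\[
\beta(\dot\omega)=\sum_{a,b}k_{ab}\,e^a\wedge e^b=\sum_ae^a\wedge\dot e^a .
\]
Then $\dot\tau=-d\beta+2\sum\dot e^a\wedge de^a$. Up to terms without derivatives of $\dot\omega$,
\begin{equation}\label{lin}
L\dot\omega=\begin{cases}(d\dot\omega_1,d\dot\omega_2,d\dot\omega_3,-d\beta)&\text{if }n=3,\\[2pt]
-d\beta-2\sum_a(*d\dot\omega_a)\,\omega_a&\text{if }n=4.\end{cases}
\end{equation}
For $n=3$ the first three components contain no further terms.

We first show that $\beta$ can be prescribed to leading order by exact variations. The algebraic device used for this is familiar from linear elasticity, see \cite{AFW}. Let $\rho=\sum\rho_{ab}e^a\wedge e^b$, with $\rho_{ab}\in C_c^\infty(B)$ skew. Write $T(\rho_{ab}\vol)=\sum_cX_{abc}\,\omega_c$, and put
\[
Y_{abc}=X_{abc}-X_{acb}-X_{bca},\qquad (U\rho)_a=\tfrac12\,d\sum_{b,c}Y_{abc}\,\iota_{e_c}\omega_b .
\]
Then $U$ has order $0$. Moreover $Y_{abc}=-Y_{acb}$ and $Y_{abc}-Y_{bac}=2X_{abc}$. Modulo operators of order $-1$ applied to $\rho$, we get $(U\rho)_a\equiv\sum_{b,c}e_c(Y_{abc})\omega_b$, and therefore
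\[
\beta(U\rho)\equiv\sum_{a,b,c}e_c(X_{abc})\,e^a\wedge e^b\equiv\rho .
\]

Now let $w\in\cF$. If $n=3$, write $w=(w_1,w_2,w_3,w_0)$ and put $\rho=-Tw_0$. If $n=4$, define $4$-forms $w_a$ by $w=-2\sum(*w_a)\omega_a$ and put $\rho=0$. In both cases let $v=(Tw_a)_{a=1}^n$ and
\[
Rw=v+U(\rho-\beta(v)).
\]
Then $d(Rw)_a=w_a$, and $\beta(Rw)-\rho$ is given by an operator of order $-2$ applied to $w$. The lemma follows from \eqref{lin}.
\end{proof}

\subsection{Corrugations}
A helical perturbation of a metric changes $\tau$ to second order in its amplitude. On the flat $3$-torus this effect was studied by Downes, Levitin, and Vassiliev \cite{DLV}. We combine it with rapid oscillation, in the manner of Nash \cite{Nas}, to add an arbitrary $3$-form to $F$ up to a small error.

Regard positive coframes as maps into $GL^+(n)$. Let $\cU$ be a bounded open set of coframes in $C^{1,\alpha}(\bar B)$, all with values in one compact subset of $GL^+(n)$. Let $\cG$ be a bounded open subset of a finite dimensional space of smooth $3$-forms with compact support in $B$.

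\begin{lemma}\label{corrugation}
For every $\eta>0$ there is a smooth map $C\colon\R^n\times\cG\times GL^+(n)\to GL^+(n)$, with $C(x,G,e)=e$ for $x$ outside a compact subset of $B$, such that
\[
\cU\times\cG\to C^\alpha(\bar B),\qquad(e,G)\mapsto F\big(C(\cdot,G,e)\big)-F(e)-G,
\]
and its Fr\'echet derivative are bounded in norm by $\eta$.
\end{lemma}

\begin{proof}
We first produce one monomial $f\,dx^i\wedge dx^j\wedge dx^k$ of $G$. Choose $\zeta\in C_c^\infty(B)$ equal to $1$ on the supports of all forms in $\cG$. Apply the Gram--Schmidt process to $dx^i,dx^j,dx^k$ in the metric of $e$, and let $u$ and $v$ be the second and third of the resulting covectors. Then $dx^i\wedge dx^j\wedge dx^k=\mu\,dx^i\wedge u\wedge v$, and $u$, $v$, and $\mu$ are smooth functions of the value of $e$. Regard $u$ and $v$ also as the columns of their components in $e$, and put
\begin{gather*}
Q_1=uu^T-vv^T,\qquad Q_2=uv^T+vu^T,\\
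h=\zeta\cos s\;Q_1-\tfrac12\mu f\sin s\;Q_2,\qquad E=\exp(\epsilon h).
\end{gather*}
Set $s=x^i/\epsilon^2$ and $\tilde e^a=\sum_bE_{ab}e^b$. Below, $O(\epsilon^m)$ stands for $\epsilon^m$ times a smooth function of $(\epsilon,x,s,G,e,\partial e)$ that is periodic in $s$. Thus $E=I+O(\epsilon)$ and $dE=\epsilon^{-2}\partial_sE\,dx^i+O(\epsilon)$.

The matrix $E$ is symmetric with determinant $1$, so $\tilde\omega_a=\sum_b(E^{-1})_{ab}\omega_b$. Hence
\[
d\tilde\omega_a=d\omega_a+\epsilon^{-2}\sum_b\partial_s(E^{-1})_{ab}\,dx^i(e_b)\vol+O(\epsilon).
\]
The middle term vanishes, because $h$ annihilates the column $(dx^i(e_b))_b$ for every $s$. Next,
\[
\tilde\tau=\tau-\epsilon^{-2}dx^i\wedge\sum_{b,c}(E\,\partial_sE)_{bc}\,e^b\wedge e^c+O(\epsilon).
\]
Only the skew part of $E\,\partial_sE$ contributes. It is $\frac12[E,\partial_sE]=\frac12\epsilon^2[h,\partial_sh]+O(\epsilon^3)$, and
\[
[h,\partial_sh]=-\tfrac12\mu f\,[Q_1,Q_2]=-\mu f\,(uv^T-vu^T).
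\]
It follows that $\tilde\tau=\tau+\mu f\,dx^i\wedge u\wedge v+O(\epsilon)$, and so
\[
F(\tilde e)=F(e)+f\,dx^i\wedge dx^j\wedge dx^k+O(\epsilon).
\]
After the substitution $s=x^i/\epsilon^2$, the remainder and its first partial derivatives in $(G,e,\partial e)$ have $C^\alpha$ norm at most a constant times $\epsilon^{1-2\alpha}=\epsilon^{1/2}$, uniformly on $\cU\times\cG$. Hence the remainder and its Fr\'echet derivative tend uniformly to zero with $\epsilon$.

For $n=3$ this finishes the proof. For $n=4$ there are four monomials, and we treat them in turn. For fixed $\epsilon$, the map $(e,G)\mapsto\tilde e\in C^{1,\alpha}(\bar B)$ has bounded derivative, and its image lies in a set of the same kind as $\cU$. Apply the construction for the next monomial on that set. By the chain rule the new error and its derivative are as small as we wish, if the new $\epsilon$ is small enough.
\end{proof}

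\subsection{Exact solutions}
Lemma \ref{parametrix} solves the linear problem up to a finite dimensional space of $3$-forms. Lemma \ref{corrugation} supplies that space, as well as the large term that we wish to add.

\begin{proposition}\label{exact}
Let $e$ be a smooth positive coframe on $\R^n$, and let $G$ be a smooth $3$-form with compact support in $B$. Then there is a smooth positive coframe $e'$, equal to $e$ outside $B$, such that $F(e')=F(e)+G$.
\end{proposition}

\begin{proof}
The operator $\cK$ is compact on $\cF$, so $LR=I+\cK$ is Fredholm. Let $\cF'$ be a closed complement of its kernel. Since $w=LRw-\cK w$, every class in the cokernel is represented by a $3$-form. The smooth $3$-forms with compact support in $B$ therefore have dense image in the cokernel, and so they span it. Choose a finite dimensional space $V$ of such forms with $\cF=LR(\cF)\oplus V$.

The smooth map
\[
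\Theta(w,\lambda)=F(e+Rw)-F(e)+\lambda ,
\]
from a neighborhood of $0$ in $\cF'\times V$ to $\cF$, vanishes at $0$ and has invertible derivative there. By the contraction principle, on any sufficiently small closed ball about $0$, every map into $\cF$ that is $C^1$ close enough to $\Theta$ has a zero. Apply Lemma \ref{corrugation}, with $\cU$ a neighborhood of $e$ and $\cG$ a neighborhood of $G$ in $\R G+V$. It makes
\[
\tilde\Theta(w,\lambda)=F\big(C(\cdot,G+\lambda,e+Rw)\big)-F(e)-G
\]
as $C^1$ close to $\Theta$ as we wish. Both maps do take values in $\cF$. Indeed, if $w$ is smooth with compact support in $B$, then so are the values, and for $n=3$ their first three components have integral zero by Stokes' theorem. The general case follows by continuity.

Let $(w,\lambda)$ be a zero of $\tilde\Theta$. Put $u=Rw$ and $e'=C(\cdot,G+\lambda,e+u)$. Then $w\in C^\alpha(\R^n)$ and $u\in C^{1,\alpha}(\R^n)$ vanish outside $B$, and $F(e')=F(e)+G$ on $\R^n$. It remains to prove that $w$ is smooth on $\R^n$.

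The operator $F$ is quasilinear and $C$ is smooth. So $u$ satisfies an equation
\[
\sum_ja^j(x,u)\,\partial_ju=a^0(x,u)
\]
with smooth coefficients. Let $\sum l^j\partial_j$ be the first order part of $L$, and put $m^j(x)=a^j(x,u(x))-l^j(x)$. The $m^j$ vanish outside $B$. If the ball and $\eta$ are small, then the linearization of $u\mapsto F(C(\cdot,G+\lambda,e+u))$ at our solution is as close to $L$ as we wish, as an operator $C^{1,\alpha}(\bar B)\to C^\alpha(\bar B)$. Applying the difference to constant and linear functions shows that the $m^j$ are then small in $C^\alpha$. The operators $\Pi_j=\partial_jR$ have order $0$ and do not depend on these choices. We may thus assume that $\sum m^j\Pi_j$ has norm at most $\frac12$ on $C^\alpha(\R^n)$. By Lemma \ref{parametrix} the equation takes the form
\begin{equation}\label{boot}
w+\sum_jm^j\Pi_jw=a^0(x,u)+\cK'w,
\end{equation}
where $\cK'$ has order $-1$.

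Suppose that $w\in C^{k,\alpha}$. Then $u$, the $m^j$, and the right side of \eqref{boot} belong to $C^{k+1,\alpha}$. Let $v$ be a derivative of $w$ of order $k$. The commutator of $\Pi_j$ with a derivative of order $k$ has order $k-1$. So differentiation of \eqref{boot} gives
\[
v+\sum_jm^j\Pi_jv\in C^{1,\alpha}.
\]
Let $\partial^h$ be a difference quotient with step $h$. The functions $\partial^hm^j$ are bounded in $C^\alpha$, uniformly in $h$. The commutators $[\partial^h,\Pi_j]$ are uniformly bounded on $C^\alpha$, since up to a translation their symbols are difference quotients in $x$ of the symbol of $\Pi_j$. Hence
\[
\|\partial^hv\|_{C^\alpha}\le\tfrac12\|\partial^hv\|_{C^\alpha}+c
\]
with $c$ independent of $h$, and $v\in C^{1,\alpha}$. By induction $w$ is smooth, and so is $e'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
We replace $\psi$ by its normalization, and undo the same conformal change at the end. By Lemma \ref{gromov} we may also assume that $\psi$ is balanced. By Lemma \ref{defect}, $H=F(e)$ is then a global $3$-form with compact support in the interior of $W$. Write $H=H_1+\dots+H_q$, where $H_j$ has compact support in the unit ball $B$ of a chart $\R^n\to\operatorname{int}W$.

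Choose an adapted coframe $e$ in the first chart, and apply Proposition \ref{exact} with $G=-H_1$. The map $e'e^{-1}\colon\R^n\to GL^+(n)$ is the identity on the connected set $\R^n\setminus B$. Hence $e'$ has a lift to the spin structure that agrees with the lift of $e$ outside $B$. We obtain a smooth metric and a balanced unit spinor on $W$, unchanged outside the ball, whose $3$-form is $H-H_1$. Repeat this with $H_2,\dots,H_q$. The final $3$-form is zero, so the final spinor is harmonic by Lemma \ref{defect}.
\end{proof}

\section{Proofs of Theorems \ref{one} and \ref{two}}\label{proofs}
We now combine the results of the preceding sections.

\begin{proof}[Proof of Theorem \ref{one}]
A singular set is characteristic by Lemma \ref{char}. Conversely, let $Z$ be characteristic, and let $\mathfrak s$ be any spin structure branched along $Z$. Take $r_0$ and $\psi$ from Proposition \ref{local}, and extend $g_N$ from $\{r\le r_0\}$ to a metric on $M$. Then $\psi$ extends to a smooth nowhere vanishing spinor on $M\setminus Z$. For $n=3$ this holds because the unit sphere of $\Sp$ is $2$-connected. For $n=4$ it holds because $\eu(\psi(r_0,\cdot))=0$.

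Let $W=M\setminus\{r<r_0/2\}$. Then $W$ is connected, and $\psi$ is harmonic near $\partial W$. If $n=3$, the forms $\omega_a(\psi)$ are closed on $\{0<r\le r_0\}$ and have length $|\psi|^2=O(r)$. Their integrals over $\{r=\epsilon\}$ are therefore independent of $\epsilon$ and of size $O(\epsilon^2)$. So \eqref{flux} holds.

Apply Theorem \ref{ext} to $W$. We obtain a smooth metric on $M$ and a nowhere vanishing harmonic spinor on $M\setminus Z$ that agree with $g_N$ and $\psi$ near $Z$. By Proposition \ref{local}(a), the covariant derivative of the spinor is square integrable, and its length extends by zero to a $C^{0,1/2}$ function on $M$. If $n=3$, the spinor is nondegenerate by Proposition \ref{local}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
The bundle $E_1$ has a nowhere vanishing section, so $\delta(Z)$ is an integer by Proposition \ref{euler}. If a nondegenerate spinor exists, then $\delta(Z)=0$ by Proposition \ref{necessary}. By Proposition \ref{local}(a) and (c), the spinor constructed in the proof of Theorem \ref{one} satisfies \eqref{nondeg} outside any neighborhood of $|\delta(Z)|$ points of $Z$. In particular it is nondegenerate when $\delta(Z)=0$.
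\end{proof}

\begin{remark}
When $\delta(Z)\ne0$, the degenerate points can be traded for $|\delta(Z)|$ isolated zeros outside $Z$. Let $s$ be a nonzero negative half-spinor, and let $\lambda_1,\dots,\lambda_4$ be nonzero real numbers with sum zero. Then $\sum_a\lambda_ax^a\gamma_as$ is harmonic on flat $\R^4$. It has a transverse zero at the origin, and both signs occur. Use $\Psi(\varphi)$ near $Z$, with $\varphi\in\Gamma(E_1)$ finite and nowhere zero, and use this model with the sign of $\delta(Z)$ in $|\delta(Z)|$ disjoint balls. By Proposition \ref{euler} these spinors extend without further zeros, and Theorem \ref{ext} applies to the complement of the tube and the balls.
\end{remark}

\end{document}
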